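\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Hyp}{\mathbb H}
\newcommand{\eps}{\varepsilon}
\newcommand{\fhi}{\varphi}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\inj}{\operatorname{inj}}
\newcommand{\tors}{\operatorname{tors}}
\newcommand{\Reg}{\operatorname{Reg}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\coker}{\operatorname{coker}}
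\newcommand{\Liouv}{\mathrm{Liouv}}

\title{Torsion in the homology of hyperbolic 3-manifolds with large injectivity radius\\
(Torsion dans l'homologie des 3-variétés hyperboliques de grand rayon d'injectivité)}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct closed hyperbolic $3$-manifolds whose injectivity radii tend to infinity, and for which the logarithm of the order of the torsion in the first homology is asymptotic to $\vol/6\pi$. This is the rate predicted by Bergeron--Venkatesh, Lê and Lück for towers of covers. We also show that it cannot be exceeded when the injectivity radius tends to infinity. The examples are finite covers of random surface bundles, and the bundle varies along the sequence. The main tool is a logarithmic integrability estimate for cocycles over the geodesic flow of a Teichmüller curve, with a bound which is linear in the rank.
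\end{abstract}

\renewcommand{\abstractname}{Résumé}
\begin{abstract}
Nous construisons des $3$-variétés hyperboliques fermées dont le rayon d'injectivité tend vers l'infini, et pour lesquelles le logarithme de l'ordre de la torsion du premier groupe d'homologie est équivalent à $\vol/6\pi$. C'est le taux prédit par Bergeron--Venkatesh, Lê et Lück pour les tours de revêtements, et nous montrons qu'il est maximal. Les exemples sont des revêtements finis de fibrés en surfaces aléatoires, le fibré variant le long de la suite. L'outil principal est une estimée d'intégrabilité logarithmique, linéaire en le rang, pour des cocycles au-dessus du flot géodésique d'une courbe de Teichmüller.
\end{abstract}

\section{Introduction}

\paragraph{Torsion and volume.} Let $M$ be a closed orientable hyperbolic $3$-manifold, and let $\tors(M)$ be the order of the torsion subgroup of $H_1(M,\Z)$. The Cheeger--Müller theorem relates this integer to determinants of Laplacians. When the injectivity radius $\inj(M)$ is large, it is tempting to replace these determinants by their counterparts on $\Hyp^3$. This predicts that $\log\tors(M)$ is close to $\vol(M)/6\pi$.

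The obstacle is that $0$ belongs to the spectrum of $\Hyp^3$ on $1$-forms. A few very small eigenvalues of $M$ could make the determinant collapse, and the local geometry does not see them.

\paragraph{The conjecture of Bergeron--Venkatesh, Lê and Lück.} Versions of the following statement were proposed in \cite{BV} (for congruence covers of arithmetic manifolds), \cite{Le} and \cite{Lu2}.

\emph{If $(M_j)$ is a tower of finite regular covers of $M$ with $\inj(M_j)\to\infty$, then $\log\tors(M_j)/\vol(M_j)$ tends to $1/6\pi$.}

The closest results that we know are the following.
\begin{enumerate}
\item \emph{Along such a tower the upper limit is at most $1/6\pi$} (Lê \cite{Le}).
\item \emph{The analogous asymptotics hold for strongly acyclic coefficients}, for which there is a spectral gap (Bergeron--Venkatesh \cite{BV}). This excludes the coefficients $\Z$.
\item \emph{Torsion can grow exponentially when the injectivity radius is not required to be large everywhere.} This happens for cyclic covers \cite{GS,Ri}, for Liu's exhausting towers of non-regular covers \cite{Li}, and for random manifolds of fixed Heegaard genus \cite{B+,Vi}.
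\item \emph{Benjamini--Schramm convergence to $\Hyp^3$ does not determine the rate.} Brock and Dunfield \cite{BD} obtain the rate $0$, and Bader, Gelander and Sauer \cite{BGS} obtain every rate by Dehn filling. These constructions allow short geodesics.
\end{enumerate}

These results leave a basic question, to which a single instance of the conjecture would give a positive answer.

\emph{Is there a sequence of closed hyperbolic $3$-manifolds, with injectivity radii tending to infinity, whose torsion grows exponentially with the volume? Can the rate be $1/6\pi$?}

To our knowledge both parts of the question were open.

\paragraph{Main result.} We answer both, and we identify $1/6\pi$ as the largest possible rate.

\begin{maintheorem}\label{main}
There is a sequence $(M_j)$ of closed orientable hyperbolic $3$-manifolds such that
$$\inj(M_j)\longrightarrow\infty\qquad\text{and}\qquad\frac{\log\tors(M_j)}{\vol(M_j)}\longrightarrow\frac1{6\pi}.$$
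Moreover, with the supremum taken over closed orientable hyperbolic $3$-manifolds,
$$\lim_{r\to\infty}\ \sup_{\inj(M)\geq r}\ \frac{\log\tors(M)}{\vol(M)}=\frac1{6\pi}.$$
\end{maintheorem}

Along this sequence the normalized analytic torsion converges to the $L^2$-torsion of $\Hyp^3$, and the regulator is negligible (Corollary \ref{analytic}).

\paragraph{The random result.} The examples fiber over the circle. Let $S$ be a closed oriented surface of genus $g\geq2$ and let $\Pi=\pi_1(S)$. Let $(\Pi_k)$ be a decreasing sequence of characteristic subgroups of finite index, with trivial intersection. Such sequences exist because $\Pi$ is finitely generated and residually finite.

If $\fhi$ belongs to the group $\Aut^+(\Pi)$ of orientation preserving automorphisms and is pseudo-Anosov, then its mapping torus $M_\fhi$ is hyperbolic, by Thurston's theorem \cite{Ot}. We denote by $M_{\fhi,k,m}$ the cover of $M_\fhi$ defined by the subgroup $\Pi_k\rtimes m\Z$ of $\Pi\rtimes_\fhi\Z$.

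\begin{maintheorem}\label{random}
For every $\eps>0$ there is a finitely supported probability measure $\nu$ on $\Aut^+(\Pi)$ with the following properties. Let $\fhi_n=\gamma_1\cdots\gamma_n$, where the $\gamma_i$ are independent with law $\nu$. Then all the $\fhi_n$, $n\geq1$, are pseudo-Anosov. For every $r>0$ there are infinitely many $k$ such that, almost surely, for all large $n$ and then all large $m$, the manifold $M=M_{\fhi_n,k,m}$ satisfies
$$\inj(M)\geq r\qquad\text{and}\qquad\left|\frac{\log\tors(M)}{\vol(M)}-\frac1{6\pi}\right|\leq\eps.$$
\end{maintheorem}

\paragraph{Remark.} Here $n$ is chosen after $k$, so the manifold which is covered changes with $k$. We do not prove the conjecture for a tower over a fixed manifold.

\paragraph{The integrability result.} Our main estimate is analogous to a result of Alvarez and Hussenot \cite{AH}. They consider a flat $\C\mathbb P^1$-bundle over a hyperbolic surface, together with a holomorphic section. They show that the logarithm of the distance from this section to a Lyapunov section of the geodesic flow is integrable. The reason is a separation of variables: one section depends only on the foot point of a vector, and the other only on an endpoint of its geodesic. As a result, nothing is lost at the exponential scale along a typical geodesic.

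We consider a similar integral for bundles of Lagrangian subspaces in the homology of the covers of $S$. Their rank tends to infinity, so we need a bound for the integral which is proportional to the rank.

Consider a holomorphic family $(\|\cdot\|_z)_{z\in\Hyp}$ of Hodge norms on a real symplectic space $V$ of dimension $2q$ (see \S\ref{hodge}). Let $e^{\delta(z,w)}$ be the norm of the identity map from $(\Lambda^qV,\|\cdot\|_z)$ to $(\Lambda^qV,\|\cdot\|_w)$. If $L$ is a Lagrangian subspace and $\ell$ generates $\Lambda^qL$, we define the \emph{loss}
$$\psi(z,w;L)=\delta(z,w)-\log\frac{\|\ell\|_w}{\|\ell\|_z}\ \geq0.$$

\begin{maintheorem}\label{integrability}
For every $z\in\Hyp$, every Lagrangian $L$ and every $t\geq0$,
$$\int_{T^1_z\Hyp}\psi(z,c_v(t);L)\,d\theta(v)\leq q\log2.$$
\end{maintheorem}

For a cocycle with no zero exponent, the integrand converges almost everywhere, as $t\to\infty$, to $-\log\|\ell\wedge\sigma^-(v)\|_z$. Here $\sigma^-$ is the stable Lyapunov section and both $q$-vectors have norm one. So Theorem \ref{integrability} is a finite time version of the integrability in \cite{AH}. We deduce it from the identity behind the Kontsevich--Zorich formula for the sum of the exponents \cite{KZ,Fo}. Related uses of the mean value property appear in \cite{AB,EKMZ}.

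Its role is the following. Torsion is governed by the \emph{eigenvalues} of the monodromy, which we cannot control in deep covers. The volume is bounded by its \emph{singular values}, which behave well in deep covers. Theorem \ref{integrability} shows that, for a suitable random product, each factor loses only a bounded amount per sheet in the passage from singular values to eigenvalues. This is negligible when the factors are long.

\paragraph{Organization of the paper.} Section \ref{prelim} collects definitions and quoted results. In Section \ref{rate} we prove the upper bound, and deduce Theorems \ref{main} and \ref{random} from a key proposition about eigenvalues. In Section \ref{walks} we bound the volume by Hodge norms, and reduce the key proposition to Theorem \ref{integrability} and to a growth estimate. These last two statements are proved in Section \ref{proofint}.

\paragraph{Notations.}
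\begin{itemize}
\item $\Hyp$ is the hyperbolic plane of curvature $-1$, $\dist$ is its distance, and $o\in\Hyp$ is a base point.
\item $c_v$ is the geodesic directed by a unit vector $v$, $G_t$ is the geodesic flow, and $d\theta$ is the uniform probability measure on $T^1_z\Hyp$.
\item $S_k\to S$ is the cover defined by $\Pi_k$. Its degree is $N_k$ and its genus is $g_k=N_k(g-1)+1\leq gN_k$.
\end{itemize}

\section{Preliminaries}\label{prelim}

\subsection{Hodge norms}\label{hodge}

\paragraph{Holomorphic families.} Choose a symplectic basis of $V$ and write vectors as $(a,b)\in\R^q\times\R^q$. A point $Z$ of the Siegel half-space is a symmetric complex matrix whose imaginary part $Y$ is positive definite. It defines the Euclidean norm
\begin{equation}\label{hodgenorm}
\|(a,b)\|^2=(a+Zb)^*\,Y^{-1}(a+Zb).
\end{equation}
A change of symplectic basis acts on $Z$ by a biholomorphism. A \emph{holomorphic family of Hodge norms} is given by a holomorphic map $z\mapsto Z(z)$ from $\Hyp$ to the Siegel half-space.

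If $Z$ is the period matrix of a compact Riemann surface, then \eqref{hodgenorm} is the norm on $H_1$ which is dual to the $L^2$ norm on harmonic $1$-forms.

\paragraph{Adapted bases.} A symplectic basis is \emph{adapted to $z$} if it is orthonormal for $\|\cdot\|_z$, that is, if $Z(z)=\mathbf iI$. These bases are permuted by the unitary group $U(q)$, which is transitive on Lagrangians. So the first $q$ vectors can be required to span a given Lagrangian. In an adapted basis, put
$$W=(Z-\mathbf iI)(Z+\mathbf iI)^{-1}.$$
This is a holomorphic map from $\Hyp$ to the symmetric matrices of operator norm $<1$, and $W(z)=0$. The group $U(q)$ acts by $W\mapsto uWu^{T}$.

Write the singular values of $W(w)$ as $\tanh s_i$, where $s_i=s_i(z,w)\geq0$. By Takagi's factorization there is an adapted basis in which $W(w)$ is diagonal with these entries. In that basis
$$\|(a,b)\|_w^2=\sum_{i=1}^q\left(e^{-2s_i}a_i^2+e^{2s_i}b_i^2\right).$$
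Thus $\delta(z,w)=\sum_is_i(z,w)$. This function is symmetric, and it satisfies the triangle inequality by its definition as the logarithm of an operator norm. The Schwarz lemma applied to $W$ gives
\begin{equation}\label{schwarz}
s_i(z,w)\leq\tfrac12\dist(z,w).
\end{equation}

\subsection{A Teichmüller curve and its covers}\label{curve}

\paragraph{The curve.} Choose a square-tiled surface of genus $g$. Its Veech group is commensurable with $SL_2(\Z)$ \cite{Ve,GJ}. Passing to a free subgroup of finite index, we obtain a free lattice $\Gamma<PSL_2(\R)$, a homomorphism from $\Gamma$ to the mapping class group of $S$, and an equivariant holomorphic map $z\mapsto X_z$ from $\Hyp$ to Teichmüller space. A hyperbolic element of $\Gamma$ is pseudo-Anosov, and its axis is sent to its Teichmüller axis.

Since $\Gamma$ is free, we can lift the homomorphism to $\Aut^+(\Pi)$. We fix a lift and regard elements of $\Gamma$ as automorphisms. Let $B=\Hyp/\Gamma$. Its geodesic flow is mixing for the Liouville probability measure $\Liouv$.

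\paragraph{The limit distance.} Since $\Pi_k$ is characteristic, $\Gamma$ acts on $V_k=H_1(S_k,\R)$ by an integral symplectic representation $\rho_k$. The lift of $X_z$ to $S_k$ depends holomorphically on $z$, and so does its period matrix. We get a holomorphic family of Hodge norms on $V_k$, and
\begin{equation}\label{equiv}
\|\rho_k(\gamma)x\|_{\gamma z}=\|x\|_z.
\end{equation}
For this family we set $F_k=\delta/N_k$ and $\psi_k=\psi/N_k$. The $F_k$ are $\Gamma$-invariant pseudodistances on $\Hyp$, and \eqref{schwarz} gives
\begin{equation}\label{lip}
F_k\leq\frac{g_k}{2N_k}\dist\leq\frac g2\dist.
\end{equation}
In particular $\psi_k(z,w;L)$ is $g$-Lipschitz in $z$ and in $w$. By Ascoli's theorem, \emph{we can replace $(\Pi_k)$ once and for all by a subsequence along which $F_k$ converges locally uniformly.} The limit $F$ is a $\Gamma$-invariant pseudodistance, and $F\leq\frac g2\dist$.

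\subsection{Mapping tori}

\paragraph{Cyclic covers.} For $\fhi\in\Gamma$, put $\mu_k(\fhi)=\sum\log^+|\alpha|$, where $\alpha$ runs over the eigenvalues of $\rho_k(\fhi)$. As $\rho_k(\fhi)$ is symplectic, $e^{\mu_k(\fhi)}$ is the spectral radius of $\Lambda^{g_k}\rho_k(\fhi)^{\pm1}$. The next lemma is classical \cite{GS,Ri}.

\begin{lemma}\label{cyclic}
For every hyperbolic $\fhi\in\Gamma$,
$$\lim_{m\to\infty}\frac{\log\tors(M_{\fhi,k,m})}{\vol(M_{\fhi,k,m})}=\frac{\mu_k(\fhi)}{N_k\vol(M_\fhi)}.$$
\end{lemma}

\begin{proof}
The volume is $mN_k\vol(M_\fhi)$. The first homology is $\Z\oplus\coker(A^m-I)$, where $A=\rho_k(\fhi)$ acts on $E=H_1(S_k,\Z)$. Write the characteristic polynomial as $P'P''$, where $P''$ collects the cyclotomic factors. Put $E'=\ker P'(A)$ and $E''=\ker P''(A)$. Then $E'\oplus E''$ has finite index in $E$. By the snake lemma, replacing $E$ by this sublattice changes the order of the torsion by a bounded factor.

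On $E''$ the minors of $A^m-I$ grow at most polynomially, hence so does the torsion. On $E'$ the cokernel has order $\prod_{P'(\alpha)=0}|\alpha^m-1|$. We conclude with Gelfond's estimate \cite{Ge}: $\log|\alpha^m-1|=o(m)$ if $\alpha$ is algebraic, has modulus one, and is not a root of unity.
\end{proof}

\paragraph{Surface groups.} Let $\widehat M_\fhi=\Hyp^3/\Pi$ be the infinite cyclic cover of $M_\fhi$. We will use three known facts.

\begin{theorem}\label{kleinian}\leavevmode
\begin{enumerate}
\item \emph{(Minsky \cite{Mi}, Rafi \cite{Ra}.)} For every compact subset of moduli space there is $\eps_0>0$ such that, if the Teichmüller axis of $\fhi$ projects into this subset, all closed geodesics of $\widehat M_\fhi$ have length at least $\eps_0$.
\item \emph{(Thurston \cite{Th}, Canary \cite{Ca}.)} Every point of $\widehat M_\fhi$ lies in the image of a $1$-Lipschitz homotopy equivalence from a closed hyperbolic surface.
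\item \emph{(Thurston \cite{Th}, Bonahon \cite{Bo}; see also \cite{AC,Ca}.)} If discrete faithful representations $\chi_j:\Pi\to PSL_2(\C)$ converge to a representation $\chi$ with no parabolic element, then the groups $\chi_j(\Pi)$ converge geometrically to $\chi(\Pi)$.
\end{enumerate}
\end{theorem}

The second item is the filling theorem. It is usually stated for simplicial hyperbolic surfaces far out in a degenerate end. The deck group moves any point into that region, and by Ahlfors' lemma the hyperbolic metric in the conformal class of such a surface dominates its singular metric.

\section{The optimal rate of growth}\label{rate}

In this section we prove Theorems \ref{main} and \ref{random}. We rely on the following key proposition, whose proof occupies Sections \ref{walks} and \ref{proofint}.

\begin{proposition}\label{key}
For every $\eps>0$ there are a finitely supported probability measure $\nu$ on $\Gamma$ and a compact set $K\subset B$ such that:
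\begin{enumerate}
\item every nonempty product of elements of the support of $\nu$ is hyperbolic, and its axis projects into $K$;
\item for all large $k$, the random walk $(\fhi_n)$ with steps of law $\nu$ satisfies almost surely
$$\liminf_{n\to\infty}\frac{\mu_k(\fhi_n)}{N_k\vol(M_{\fhi_n})}\geq\frac{1-\eps}{6\pi}.$$
\end{enumerate}
\end{proposition}

\subsection{The upper bound}

Our manifolds do not cover a common base, so we have to extend Lê's inequality \cite{Le} to arbitrary sequences. Small times are treated as in \cite{BV}. The two graph estimates below are in the spirit of \cite{Ly} and \cite{Le}.

\paragraph{The Cheeger--Müller formula.} Let $\Delta_p$ be the Laplacian on $p$-forms of $M$, and let $\det'$ denote the zeta-regularized determinant. Put
$$\tau(M)=\tfrac12\log{\det}'\Delta_1-\tfrac32\log{\det}'\Delta_0.$$
Let $\Reg(M)$ be the covolume of $H^1(M,\Z)$ in the space of harmonic $1$-forms with the $L^2$ norm. The theorem of Cheeger and Müller \cite{Ch,Mu} reads (see \cite{BV,BD})
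\begin{equation}\label{CM}
\log\tors(M)=\tau(M)-2\log\Reg(M)+\log\vol(M).
\end{equation}

\begin{proposition}\label{upper}
Let $(M_j)$ be closed orientable hyperbolic $3$-manifolds with $\inj(M_j)\to\infty$. Then
$$\limsup\frac{\tau(M_j)}{\vol(M_j)}\leq\frac1{6\pi}\qquad\text{and}\qquad\liminf\frac{\log\Reg(M_j)}{\vol(M_j)}\geq0.$$
Consequently $\limsup\log\tors(M_j)/\vol(M_j)\leq1/6\pi$.
\end{proposition}

\paragraph{A net.} Assume that $\inj(M)\geq10$. Choose a maximal $1$-separated set $x_1,\dots,x_N$ in $M$, and join two of these points by a geodesic segment when their distance is at most $3$. The resulting graph is connected, and its fundamental group maps onto $\pi_1(M)$. Its degrees are bounded by a universal constant $d$, and $N$ is comparable to $\vol(M)$.

We write $\Theta_p(t)=\Tr e^{-t\Delta_p}$, and $b_p$ for the Betti numbers. In the next two lemmas $c$ and $C$ denote positive universal constants.

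\begin{lemma}\label{functions}
For $t\geq1$ we have $\Theta_0(t)-1\leq C\vol(M)\,t^{-1/2}$.
\end{lemma}

\begin{proof}
Let $1\leq l\leq N$ be an integer. From a rooted spanning tree, repeatedly cut off a minimal descendant subtree with at least $l$ vertices. Attach what finally remains to the last piece. This partitions the vertices into at most $N/l$ connected pieces, each of size at most $(d+1)l$.

Let $u$ be a smooth function and let $u_i$ be its mean on the ball $B(x_i,1)$. The Poincaré inequality on balls of radius at most $4$ gives
$$\sum_{i\sim j}(u_i-u_j)^2\leq C\int|du|^2,\qquad\int u^2\leq C\sum_iu_i^2+C\int|du|^2.$$
If the $u_i$ have zero sum on each piece, the Cauchy--Schwarz inequality along paths gives $\sum u_i^2\leq Cl^2\sum_{i\sim j}(u_i-u_j)^2$. So $\int u^2\leq Cl^2\int|du|^2$ on a subspace of codimension at most $N/l$.

Let $0=\lambda_0<\lambda_1\leq\dots$ be the spectrum of $\Delta_0$. Taking $l=\lceil N/i\rceil$ in the min-max principle, we get $\lambda_i\geq c(i/N)^2$ for $1\leq i\leq N$. Therefore
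$$\Theta_0(t)-1\leq\sum_{i\geq1}e^{-cti^2/N^2}+e^{-c(t-1)}\Theta_0(1).$$
The sum is at most $CNt^{-1/2}$, and $\Theta_0(1)\leq C\vol(M)$ by bounded geometry.
\end{proof}

\begin{lemma}\label{regulator}
With $b=b_1$, we have $\Reg(M)\geq C^{-b}\binom{N+b}{b}^{-1/2}$.
\end{lemma}

\begin{proof}
Choose a spanning tree and $b$ further edges whose fundamental cycles $y_1,\dots,y_b$ form a basis of $H_1(M,\R)$. Let $\mathcal E$ be the set of these $N-1+b$ edges. The fundamental cycle matrix of a graph is totally unimodular. Hence, in $\Lambda^b\ell^2(\mathcal E)$,
$$\|y_1\wedge\dots\wedge y_b\|^2\leq\binom{N+b}{b}.$$
Integration along edges defines a map $J$ from harmonic $1$-forms to $\ell^2(\mathcal E)$. By interior elliptic estimates and bounded overlap, its norm is at most $C$.

Let $\alpha_1,\dots,\alpha_b$ be harmonic forms giving a basis of $H^1(M,\Z)$. The determinant of their periods over the $y_j$ is a nonzero integer. Thus
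$$1\leq|\langle J\alpha_1\wedge\dots\wedge J\alpha_b,\;y_1\wedge\dots\wedge y_b\rangle|\leq C^b\Reg(M)\binom{N+b}{b}^{1/2}.\qedhere$$
\end{proof}

\paragraph{Proof of Proposition \ref{upper}.} The pointwise heat traces of $\Hyp^3$ are \cite{Lo}
$$h_0(t)=\frac{e^{-t}}{(4\pi t)^{3/2}},\qquad h_1(t)=\frac{e^{-t}+2+4t}{(4\pi t)^{3/2}}.$$
Fix $t_0\geq1$. For $t\leq t_0$ the heat kernels of $\Hyp^3$ at distance $x$ are $O(t^{-3/2}e^{-x^2/5t})$ (see \cite[\S3]{BV}). The number of deck transformations moving a given point by at most $x$ is $O(e^{2x})$. Summing over the nontrivial ones gives, for $p=0,1$,
\begin{equation}\label{heat}
\sup_{0<t\leq t_0}\frac1t\left|\frac{\Theta_p(t)}{\vol(M_j)}-h_p(t)\right|\longrightarrow0\qquad(j\to\infty).
\end{equation}
Since $b_1\leq\Theta_1(t_0)$ and $h_1(t_0)\to0$ as $t_0\to\infty$, we have $b_1(M_j)=o(\vol(M_j))$. Lemma \ref{regulator} now gives the assertion about the regulator.

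Define, by analytic continuation in $s$,
$$\mathcal R_{t_0}(a)=\frac d{ds}\Big|_{s=0}\ \frac1{\Gamma(s)}\int_0^{t_0}t^{s-1}a(t)\,dt.$$
This equals $\int_0^{t_0}a(t)\,dt/t$ when $a(t)=O(t)$. By definition of the determinant,
$$-\log{\det}'\Delta_p=\mathcal R_{t_0}(\Theta_p-b_p)+\int_{t_0}^\infty(\Theta_p(t)-b_p)\frac{dt}t.$$
For $p=1$ the last integral contributes a nonpositive term to $\tau$. For $p=0$ it is bounded by Lemma \ref{functions}. Using \eqref{heat} and $b_p=o(\vol(M_j))$, we obtain
$$\limsup\frac{\tau(M_j)}{\vol(M_j)}\leq\mathcal R_{t_0}\left(\frac{e^{-t}-1-2t}{(4\pi t)^{3/2}}\right)+Ct_0^{-1/2}.$$
For $\beta>0$ we have $\mathcal R_{t_0}(t^{-\beta})=-t_0^{-\beta}/\beta$. So as $t_0\to\infty$ the right-hand side tends to $\Gamma(-3/2)/(4\pi)^{3/2}=1/6\pi$. The last assertion follows from \eqref{CM}.\hfill$\square$

\subsection{Injectivity radii of the covers}

The depth of cover needed to remove short geodesics must not depend on the length of the monodromy. This is why Proposition \ref{key} keeps the axes in a compact set.

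\begin{proposition}\label{injectivity}
Let $K\subset B$ be compact and let $r>0$. For all large $k$ the following holds. If $\fhi\in\Gamma$ is hyperbolic and its axis projects into $K$, then $\inj(M_{\fhi,k,m})\geq r$ for all $m$ large enough in terms of $\fhi$.
\end{proposition}

\begin{proof}
Represent the fibration of $M_\fhi$ by a closed $1$-form. This form is bounded. So the translation lengths of the elements of $\Pi_k\rtimes m\Z$ outside $\Pi_k$ are at least a constant times $m$. It remains to show that for large $k$, uniformly in $\fhi$, the nontrivial elements of $\Pi_k$ have translation length at least $2r$.

Suppose not. Then there are $k_j\to\infty$, monodromies $\fhi^{(j)}$ with axes over $K$, and nontrivial elements $a_j\in\Pi_{k_j}$ of translation length less than $2r$. Let $\chi_j:\Pi\to PSL_2(\C)$ be the holonomy of $\widehat M_{\fhi^{(j)}}$. Conjugate it so that the axis of $\chi_j(a_j)$ passes through a fixed point $x\in\Hyp^3$.

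By the first two items of Theorem \ref{kleinian}, the image of $x$ lies on the $1$-Lipschitz image of a hyperbolic surface with systole at least $\eps_0$. By Mumford's theorem, such pointed surfaces form a compact family up to marking. So, after composing $\chi_j$ with an automorphism of $\Pi$, we may assume that a fixed generating set moves $x$ by a bounded amount. This modifies $a_j$, but keeps it in the characteristic subgroup $\Pi_{k_j}$.

After extraction, $\chi_j$ converges to some $\chi$, and $\chi_j(a_j)$ converges in $PSL_2(\C)$. All nontrivial elements have translation length at least $\eps_0$ for the $\chi_j$, hence for $\chi$. By the third item of Theorem \ref{kleinian}, the limit of $\chi_j(a_j)$ is $\chi(a)$ for some $a\in\Pi$. Then $\chi_j(a^{-1}a_j)$ tends to the identity, which forces $a_j=a$ for large $j$. So $a$ is a nontrivial element of $\bigcap\Pi_k$, a contradiction.
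\end{proof}

\subsection{End of the proofs of the main theorems}

\paragraph{Proposition \ref{key} implies Theorem \ref{random}.} Take the measure $\nu$ given by Proposition \ref{key}. By Proposition \ref{upper} we can increase $r$ so that $\log\tors(M)/\vol(M)\leq1/6\pi+\eps$ whenever $\inj(M)\geq r$. For all large $k$ in our subsequence, Proposition \ref{injectivity} gives the bound on the injectivity radius, and hence the upper bound on the torsion. The lower bound follows from Proposition \ref{key} and Lemma \ref{cyclic}, because $(1-\eps)/6\pi>1/6\pi-\eps$.\hfill$\square$

\paragraph{Proof of Theorem \ref{main}.} Theorem \ref{random} with $\eps=1/j$ and $r=j$ provides $M_j$. The second assertion follows from the first one and Proposition \ref{upper}.\hfill$\square$

\medskip
In view of \eqref{CM}, neither inequality of Proposition \ref{upper} can be strict along any subsequence of $(M_j)$. This gives:

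\begin{coro}\label{analytic}
The sequence of Theorem \ref{main} satisfies $\tau(M_j)/\vol(M_j)\to1/6\pi$ and $\log\Reg(M_j)=o(\vol(M_j))$.
\end{coro}

\section{Random mapping tori}\label{walks}

\subsection{Comparison between volume and Hodge norms}

\begin{proposition}\label{volume}
For every hyperbolic $\fhi\in\Gamma$,
$$\frac{\vol(M_\fhi)}{6\pi}\leq F(o,\fhi o).$$
\end{proposition}

\paragraph{Remark.} The base point is arbitrary. If we take it on the axis and use the first inequality of \eqref{lip}, we recover for these monodromies the inequality of Kojima and McShane \cite{KM}, with the same constant: $\vol(M_\fhi)\leq3\pi(2g-2)\log\lambda$, where $\lambda$ is the dilatation.

\paragraph{The chain map.} Give $S$ a cell structure with one vertex, $2g$ smooth edges and one face. Represent $\fhi$ by a cellular map. Its lift to the universal cover $\widetilde S$ defines bounded operators $A_p$ on the spaces $\ell^2C_p(\widetilde S)$, with $A_pa=\fhi(a)A_p$ for $a\in\Pi$.

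Let $P$ be the orthogonal projection onto harmonic $1$-chains. Its von Neumann trace is $\tr P=2g-2$. The positive operator
$$Q=PA_1^*PA_1P$$
commutes with $\Pi$. The cellular map also lifts to $S_k$, and we define $P_k$ and $Q_k$ on $C_1(S_k,\R)$ in the same way.

\begin{lemma}\label{ltwo}
We have $\vol(M_\fhi)/6\pi\leq\frac12\tr\log(I+Q)+(g-1)\log2$.
\end{lemma}

\begin{proof}
The spaces $\mathcal C_p=\bigoplus_{j\in\Z}\ell^2C_p(\widetilde S)$ are finitely generated Hilbert modules over $\pi_1(M_\fhi)$. Let $T_p$ be the equivariant operator which sends the $j$-th summand to the next one by $A_p$. The $L^2$-chain complex of the mapping torus is the cone of $I-T$.

Each $I-T_p$ is injective. Indeed, for $|\zeta|=1$, multiplying the $j$-th summand by $\zeta^j$ conjugates $T_p$ to $\zeta T_p$ and preserves von Neumann dimensions. So the spaces $\ker(I-\zeta T_p)$ all have the same dimension. They are linearly independent and infinite in number, hence zero.

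With the sign convention of \cite{Lu1}, the $L^2$-torsion of a closed hyperbolic $3$-manifold is $-\vol/6\pi$ \cite[Theorem 4.3]{Lu1}. Computed on the cone, as in \cite[\S8]{DFL}, this says
\begin{equation}\label{cone}
\frac{\vol(M_\fhi)}{6\pi}=\log\det(I-T_1)-\log\det(I-T_0)-\log\det(I-T_2).
\end{equation}
Here $\det$ is the Fuglede--Kadison determinant. The three terms are finite because $\pi_1(M_\fhi)$ is residually finite \cite[Chapter 13]{Lu1}.

As $\Pi$ is not amenable, $\partial_1:\mathcal C_1\to\mathcal C_0$ is onto, and $\partial_2:\mathcal C_2\to\mathcal C_1$ is injective with closed image. The operator $T_1$ preserves the filtration $\operatorname{im}\partial_2\subset\ker\partial_1\subset\mathcal C_1$. On the first and last graded pieces it is conjugate to $T_2$ and $T_0$. The middle piece is the module $\mathcal H$ of harmonic chains, of dimension $2g-2$, and we call $T_{\mathcal H}$ the induced operator. The argument above shows that $I-T_{\mathcal H}$ is injective. By the formula for block triangular determinants \cite[Theorem 3.14]{Lu1}, \eqref{cone} becomes
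$$\frac{\vol(M_\fhi)}{6\pi}=\log\det(I-T_{\mathcal H})=\tfrac12\tr\log\big((I-T_{\mathcal H})^*(I-T_{\mathcal H})\big).$$
Now $(I-T_{\mathcal H})^*(I-T_{\mathcal H})\leq2(I+T_{\mathcal H}^*T_{\mathcal H})$, and $T_{\mathcal H}^*T_{\mathcal H}$ acts as $Q$ on each summand. The lemma follows from the monotonicity of $\tr\log$.
\end{proof}

\paragraph{Passing to finite covers.} The function $\log(1+x)$ is continuous at $0$, so small eigenvalues play no role in the next lemma.

\begin{lemma}\label{approx}
We have $\tr\log(I+Q)=\lim_kN_k^{-1}\Tr\log(I+Q_k)$.
\end{lemma}

\begin{proof}
The norms of the $Q_k$ are bounded, so it suffices to prove the convergence of moments. Let $\Delta$ and $\Delta^{(k)}$ be the cellular Laplacians on $1$-chains of $\widetilde S$ and $S_k$. Let $b$ be larger than all their norms, and put $p_l(x)=(1-x/b)^l$.

In the definitions of $Q$ and $Q_k$, replace $P$ by $p_l(\Delta)$ and $P_k$ by $p_l(\Delta^{(k)})$. We obtain a matrix over the group ring $\R\Pi$ and its reduction modulo $\Pi_k$. Since $\bigcap\Pi_k$ is trivial, the normalized traces of any fixed power agree for large $k$.

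It remains to bound the error made in this replacement. We have $\tr(p_l(\Delta)-P)^2\to0$ as $l\to\infty$. Moreover,
$$\frac1{N_k}\Tr\big(p_l(\Delta^{(k)})-P_k\big)^2=\frac{\Tr p_l(\Delta^{(k)})^2-2g_k}{N_k}.$$
As $k\to\infty$ this tends to $\tr p_l(\Delta)^2-(2g-2)=\tr(p_l(\Delta)-P)^2$. By the Cauchy--Schwarz inequality for traces, the error in each moment tends to $0$ when $k\to\infty$ and then $l\to\infty$.
\end{proof}

The space $V_k$ carries a \emph{cellular norm}, the $\ell^2$ norm of the harmonic chain in each class. The following comparison is standard (compare \cite{Do}).

\begin{lemma}\label{norms}
The cellular norm and $\|\cdot\|_o$ are equivalent, with a constant independent of $k$.
\end{lemma}

\begin{proof}
We compare the dual norms on $H^1(S_k,\R)$. They are the least $\ell^2$ norm of a cocycle, and the least $L^2$ norm of a closed form, in a given class.

The period of a harmonic form along an edge is bounded by a constant times its $L^2$ norm on a fixed neighbourhood of the edge. This gives one inequality.

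For the other, choose a smooth compactly supported function $\xi$ on $\widetilde S$ whose $\Pi$-translates sum to $1$. A cocycle on $S_k$ lifts to the coboundary of a function $u$ on the set $\Pi$ of vertices of $\widetilde S$. The form $d\sum_{a\in\Pi}u(a)\,\xi\circ a^{-1}$ descends to $S_k$ and represents the same class. At each point it is bounded by a constant times the sum of the absolute values of the cocycle on the edges within a fixed distance. The constants depend only on data chosen on $S$.
\end{proof}

\paragraph{Proof of Proposition \ref{volume}.} The nonzero eigenvalues of $Q_k$ are the squares of the $2g_k$ singular values of $\rho_k(\fhi)$ for the cellular norm. By Lemma \ref{norms} and \eqref{equiv}, these singular values agree with the numbers $e^{\pm s_i(o,\fhi o)}$ up to a uniformly bounded factor. Hence
$$\frac1{2N_k}\Tr\log(I+Q_k)\leq F_k(o,\fhi o)+C,$$
where $C$ depends on neither $k$ nor $\fhi$. Lemmas \ref{ltwo} and \ref{approx} give $\vol(M_\fhi)/6\pi\leq F(o,\fhi o)+C'$, with $C'$ independent of $\fhi$. Applying this to $\fhi^n$, we get
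$$n\,\frac{\vol(M_\fhi)}{6\pi}\leq F(o,\fhi^no)+C'\leq nF(o,\fhi o)+C'.$$
Divide by $n$ and let $n\to\infty$.\hfill$\square$

\subsection{From integrability to eigenvalues}

\paragraph{Growth along typical geodesics.} For $v\in T^1B$, put $F(v,t)=F(c_v(0),c_v(t))$. This does not depend on the lift of $v$ to $T^1\Hyp$. We postpone the proof of the next statement to \S\ref{linear}.

\begin{proposition}\label{growth}
There is $\kappa>0$ such that $F(v,t)/t\to\kappa$ as $t\to\infty$, for Liouville almost every $v$.
\end{proposition}

\paragraph{The law of the steps.} Fix $v_0\in T^1_o\Hyp$ and a small $\eta\in(0,1)$, such that the disc of radius $\eta$ about $o$ embeds in $B$. Let $\widetilde U$ be the $\eta$-neighbourhood of $v_0$ in $T^1\Hyp$, and let $U$ be its image in $T^1B$. For $R>0$, put
$$\Omega_R=\{v\in U:\ G_R(v)\in U\ \text{ and }\ F(v,R)\geq\kappa R/2\}.$$
By mixing and Proposition \ref{growth}, for all large $R$ we have
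$$\Liouv(\Omega_R)\geq p,\qquad\text{where }p=\tfrac12\Liouv(U)^2.$$
A vector $v\in\Omega_R$ has a unique lift $\tilde v\in\widetilde U$, and there is a unique $\gamma(v)\in\Gamma$ with $G_R(\tilde v)\in\gamma(v)\widetilde U$. Let $\nu_R$ be the law of $\gamma(v)$ when $v$ is distributed according to the normalized Liouville measure on $\Omega_R$.

The points $o$ and $\gamma(v)o$ are within distance $1$ of $c_{\tilde v}(0)$ and $c_{\tilde v}(R)$ respectively. So $\nu_R$ has finite support, and by \eqref{lip},
\begin{equation}\label{mean}
E_R:=\int F(o,\gamma o)\,d\nu_R(\gamma)\geq\frac{\kappa R}2-g.
\end{equation}

\begin{lemma}\label{axes}
If $\eta$ is small enough and $R$ is large enough, then $\nu_R$ satisfies the first assertion of Proposition \ref{key}.
\end{lemma}

\begin{proof}
Let $\gamma$ be in the support. The segment $[o,\gamma o]$ has length at least $R-2$. For small $\eta$, its initial and final directions make angles at most $\pi/4$ with $v_0$ and $\gamma v_0$.

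Given $\fhi=\gamma_1\cdots\gamma_n$, consider the broken line with successive vertices $\fhi^j\gamma_1\cdots\gamma_io$, where $j\in\Z$ and $0\leq i<n$. Its sides are long and its angles are at least $\pi/2$. So it is a quasigeodesic with universal constants, and $\fhi$ translates along it. Therefore $\fhi$ is hyperbolic, and its axis stays within $R+C$ of $\Gamma o$ for a universal constant $C$.
\end{proof}

We fix $\eta$, hence $p$, from now on. The next lemma is where Theorem \ref{integrability} is used.

\begin{lemma}\label{loss}
There is a constant $C_0$ such that, for all large $R$, all $k$ and all Lagrangians $L\subset V_k$,
$$\int\psi_k(o,\gamma o;L)\,d\nu_R(\gamma)\leq C_0.$$
\end{lemma}

\begin{proof}
Since $\psi_k$ is $g$-Lipschitz in each of its two points,
$$\psi_k(o,\gamma(v)o;L)\leq\psi_k(c_{\tilde v}(0),c_{\tilde v}(R);L)+2g.$$
The loss is nonnegative. So we may bound its integral over the lift of $\Omega_R$ by its integral over all unit vectors based in the disc of radius $\eta$ about $o$. By Theorem \ref{integrability}, its mean on each unit tangent circle is at most $(g_k/N_k)\log2\leq g\log2$. We can take $C_0=2g+(g\log2)/p$.
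\end{proof}

\paragraph{Proof of Proposition \ref{key}.} By \eqref{mean} we can choose $R$ so large that the two lemmas above apply and $\eps E_R\geq C_0+1$. Let $\nu=\nu_R$. As $\nu$ has finite support, for all large $k$ we have $\int F_k(o,\gamma o)\,d\nu\geq E_R-1$. Fix such a $k$.

Let $\ell_0$ be a unit generator of $\Lambda^{g_k}L_0$, where $L_0\subset V_k$ is a Lagrangian. Put
$$\mathcal A_n=\Lambda^{g_k}\rho_k(\fhi_n)^{-1},\qquad\ell_n=\mathcal A_n\ell_0,\qquad L_n=\rho_k(\fhi_n)^{-1}L_0.$$
By \eqref{equiv} we have $\|\ell_n\|_o=\|\ell_{n-1}\|_{\gamma_no}$, and so
$$\frac1{N_k}\log\frac{\|\ell_n\|_o}{\|\ell_{n-1}\|_o}=F_k(o,\gamma_no)-\psi_k(o,\gamma_no;L_{n-1}).$$
The variables separate: $L_{n-1}$ depends only on the previous steps, and $\gamma_n$ is independent of them. Lemma \ref{loss} therefore applies conditionally on $L_{n-1}$. Summing the expectations gives
$$\mathbb E\log\|\mathcal A_n\|\geq\mathbb E\log\|\ell_n\|_o\geq nN_k(E_R-1-C_0)\geq nN_k(1-\eps)E_R.$$
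Thus the top Lyapunov exponent of $(\mathcal A_n)$ is at least $N_k(1-\eps)E_R$.

We now use a theorem of Aoun and Sert \cite{AS}. For a product of $n$ independent, identically distributed invertible matrices with finite second logarithmic moment, the logarithm of the spectral radius divided by $n$ converges almost surely to the top Lyapunov exponent. No irreducibility is required. Hence, almost surely,
$$\lim_{n\to\infty}\frac{\mu_k(\fhi_n)}n\geq N_k(1-\eps)E_R.$$
On the other hand, Proposition \ref{volume} and the law of large numbers give, almost surely,
$$\frac{\vol(M_{\fhi_n})}{6\pi}\leq F(o,\fhi_no)\leq\sum_{i=1}^nF(o,\gamma_io)=nE_R+o(n).$$
Dividing these two estimates proves the second assertion. The first one is Lemma \ref{axes}.\hfill$\square$

\section{Proof of the integral estimates}\label{proofint}

It remains to prove Theorem \ref{integrability} and Proposition \ref{growth}. In both cases we replace $\delta$ by a nearby function whose Laplacian is known.

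\subsection{Integrability over the unit tangent circles}

For a holomorphic family of Hodge norms in dimension $2q$, put
$$D(z,w)=\sum_{i=1}^q\log\cosh s_i(z,w).$$
Since $s-\log2\leq\log\cosh s\leq s$ for $s\geq0$, we have
\begin{equation}\label{close}
0\leq\delta-D\leq q\log2.
\end{equation}
The next lemma is a form of the identity of \cite{KZ}.

\begin{lemma}\label{harmonic}
Let $z\in\Hyp$, let $L$ be a Lagrangian, and let $\ell$ generate $\Lambda^qL$. The function
$$w\longmapsto\log\frac{\|\ell\|_w}{\|\ell\|_z}-D(z,w)$$
is harmonic on $\Hyp$ and vanishes at $z$.
\end{lemma}

\begin{proof}
Choose a basis adapted to $z$ whose first $q$ vectors span $L$. By \eqref{hodgenorm} their Gram matrix at $w$ is $Y(w)^{-1}$. Hence $\|\ell\|_w^2/\|\ell\|_z^2=1/\det Y(w)$. From $Z=\mathbf i(I+W)(I-W)^{-1}$ we get
$$Y=(I-W)^{-1}(I-WW^*)(I-W^*)^{-1}.$$
Moreover $\det(I-WW^*)=\prod_i(\cosh s_i)^{-2}$. So the function in the statement equals $\log|\det(I-W(w))|$. The matrix $W$ is holomorphic, has norm less than $1$, and vanishes at $z$. The lemma follows.
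\end{proof}

\paragraph{Proof of Theorem \ref{integrability}.} The function of Lemma \ref{harmonic} has mean zero on every circle centered at $z$. Therefore
$$\int_{T^1_z\Hyp}\psi(z,c_v(t);L)\,d\theta(v)=\int_{T^1_z\Hyp}(\delta-D)(z,c_v(t))\,d\theta(v).$$
By \eqref{close} this is at most $q\log2$.\hfill$\square$

\subsection{Linear growth of the limit distance}\label{linear}

We return to the covers $S_k$ and put $D_k=D/N_k$. By \eqref{close},
\begin{equation}\label{closek}
0\leq F_k-D_k\leq g\log2.
\end{equation}

\paragraph{The Laplacian.} Let $\Delta_w$ be the hyperbolic Laplacian, with the sign for which subharmonic functions have nonnegative Laplacian. By Lemma \ref{harmonic},
$$\Phi_k(w):=\Delta_wD_k(z,w)=\frac1{N_k}\Delta_w\log\|\ell\|_w$$
does not depend on $z$. It is therefore $\Gamma$-invariant.

The function $w\mapsto2\log\cosh(\dist(z,w)/2)$ has Laplacian $1$. By \eqref{schwarz}, $D_k(z,\cdot)$ lies between $0$ and $g/2$ times this function, with equality at $z$. Comparing Laplacians at $z$ gives $0\leq\Phi_k\leq g/2$. Let $\kappa_k$ be the mean of $\Phi_k$ on $B$.

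\paragraph{Averaging.} By Green's formula, the mean of $D_k(z,\cdot)$ on the circle of radius $t$ about $z$ is the integral of $\Phi_k$ against a nonnegative radial kernel centered at $z$. Testing on the radial function above shows that this kernel has mass $2\log\cosh(t/2)$. A radial kernel is symmetric, so averaging over $z\in B$ gives
\begin{equation}\label{average}
\int_{T^1B}D_k(c_v(0),c_v(t))\,d\Liouv(v)=2\kappa_k\log\cosh(t/2).
\end{equation}

\paragraph{Proof of Proposition \ref{growth}.} Let $\kappa\geq0$ be a limit point of $(\kappa_k)$. By \eqref{closek}, \eqref{average} and dominated convergence,
$$\int_{T^1B}F(v,t)\,d\Liouv(v)=\kappa t+O(1).$$
The function $F(v,t)$ is subadditive over the ergodic flow $G_t$, and it is at most $gt/2$. By Kingman's theorem, $F(v,t)/t\to\kappa$ almost everywhere.

Suppose that $\kappa=0$. We have $(F_k-g\log2)^+\leq D_k$, so \eqref{average} shows that, for each $t$, $F(v,t)\leq g\log2$ for almost every $v$. By continuity $F\leq g\log2$ everywhere. But for a hyperbolic $\fhi\in\Gamma$, Proposition \ref{volume} gives $F(o,\fhi^no)\geq n\vol(M_\fhi)/6\pi$, which is unbounded. Hence $\kappa>0$.

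This proves Proposition \ref{growth}, and completes the proofs of Proposition \ref{key} and of Theorems \ref{main} and \ref{random}.\hfill$\square$

\end{document}
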